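\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathbf i}
\newcommand{\fast}{\mathsf C_\lambda}
\newcommand{\slow}{\mathsf N_\lambda}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\title{Decomposition of Ising Gibbs distributions into TAP states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove that at every temperature, an Ising model with a bounded and
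delocalized interaction matrix is a mixture of Thouless--Anderson--Palmer
(TAP) states. Up to small errors, the magnetization of each state solves the
adaptive TAP equations, its covariance is a resolvent of the interaction
matrix, and its cavity fields are Gaussian. Delocalization is a deterministic
condition. It holds for mean-field matrices, Gaussian spin glasses with
general variance profiles, orthogonally invariant spin glasses, and
frustrated models with no disorder. For orthogonally invariant models we also
prove the Parisi--Potters equations at every temperature, for a decomposition
which carries only $o(n)$ information.
\end{abstract}
\tableofcontents

\section{Introduction}

Let $A$ be a real symmetric $n\times n$ matrix and let $h\in\R^n$. The
\emph{Ising model} $(A,h)$ is the distribution on $\{-1,1\}^n$ which gives
$x$ a weight proportional to $e^{f(x)}$, where
\[
f(x)=\tfrac12\ip x{Ax}+\ip hx .
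\]
The inverse temperature is absorbed into $A$ and $h$. A basic aim is to split
this distribution into states, each described by a closed system of equations
for its mean $m$.

When $\Tr A^2=o(n)$, naive mean-field theory achieves this. Following work on
the partition function \cite{CD,BM,E1}, Eldan and Gross \cite{EG} proved that
such a model, with bounded row sums, is close to a mixture of product
measures with $m\approx\tanh(h+Am)$. Their theorem needs neither randomness
nor high temperature.

Spin glasses have $\Tr A^2$ of order $n$, and the equation then acquires a
correction:
\begin{equation}\label{eq:tap}
m_i=\tanh\big(h_i+(Am)_i-V_im_i\big).
\end{equation}
The coefficients $V_i$ were found by Thouless, Anderson and Palmer
\cite{TAP} for the Sherrington--Kirkpatrick (SK) model, and by Parisi and
Potters \cite{PP} for orthogonal matrices. Opper and Winther \cite{OW}
assumed that cavity fields are Gaussian, and derived an ``adaptive'' rule for
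an individual matrix $A$. It says that the covariance of the state is
\begin{equation}\label{eq:ow}
\Sigma=(\Lambda-A)^{-1},\qquad
\Lambda=\diag\Big(V_i+\frac1{1-m_i^2}\Big),
\end{equation}
and that $V$ is determined by the conditions $\Sigma_{ii}=1-m_i^2$.

At high temperature, \eqref{eq:tap} is known for the SK model \cite{Ta,Ch}
and for orthogonally invariant models \cite{FLS}, and \eqref{eq:ow} is known
for the SK model \cite{EAG,BSXY}. Fan, Misiakiewicz, Wang and Wen \cite{FMWW}
obtain the replica symmetric description for $\|A\|<1/2$, including certain
deterministic matrices. At low temperature, TAP equations are known for
Gaussian mixed $p$-spin models \cite{AJ,CT,CPS}, by arguments which use the
Parisi theory. Recent preprints treat the free energy of orthogonally
invariant Ising models \cite{OAI} and of spherical models with general
matrices \cite{BBF}.

In this paper we prove \eqref{eq:tap} and \eqref{eq:ow} at every temperature,
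under a deterministic condition on $A$. The proof does not pass through the
partition function, and uses only the single-site conditional probabilities.
It therefore applies out of equilibrium as well. Our results are as follows.
\begin{itemize}
\item \textbf{Theorem \ref{thm:main}} decomposes every Ising model with a
bounded, delocalized matrix into states which approximately satisfy
\eqref{eq:tap} and \eqref{eq:ow} and have Gaussian cavity fields.
\item \textbf{Corollary \ref{cor:gauss}} makes the equations explicit for
Gaussian couplings with a general variance profile. The field may depend on
the couplings in any way.
\item \textbf{Corollaries \ref{cor:glauber} and \ref{cor:ld}} give the same
decomposition for Glauber dynamics from an arbitrary start, and for
smoothed-cutoff distributions from large deviation theory.
\item \textbf{Theorem \ref{thm:inv}} proves the Parisi--Potters equations for
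orthogonally invariant models at every temperature. Here the states are small
tilts of the Gibbs distribution, as in \cite{EG}.
\end{itemize}

\section{Background and notation}

Let $\mathcal C_n=\{-1,1\}^n$, with $n\ge2$. For vectors, $|\cdot|$ is the
Euclidean norm and $\|\cdot\|_1$ the one-norm. Scalar functions act on
vectors entrywise. For matrices, $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$
are the operator, Frobenius and nuclear norms. We often use
$\sum_i|M_{ii}|\le\|M\|_*$. For a random vector we write
$\Var U=\E|U-\E U|^2$. By $\Gamma$ we mean a fresh standard Gaussian vector,
$W_p$ is the Wasserstein distance, and $\ii=\sqrt{-1}$. The diagonal of $A$
does not affect the model. We take it to be zero, except in Theorem
\ref{thm:inv} and its proof.

\subsection{Three motivating examples}\label{sec:ex}

Fix $K\ge1$, which may be arbitrarily large, and let $n\to\infty$.

\paragraph{Gaussian couplings.} The entries $A_{ij}\sim N(0,s_{ij})$, $i<j$,
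are independent, with $s_{ij}=s_{ji}$, $s_{ii}=0$, $\sum_js_{ij}\le K$ and
$\max s_{ij}\to0$. We assume that $\|A\|\le K$ with probability tending to
one. The SK model is $s_{ij}=\beta^2/n$. Multi-species models are included,
and so, by \cite{BvH}, is the spin glass on any regular graph of degree at
least $\log n$.

\paragraph{Orthogonally invariant couplings.} Here $A=ODO^T$, where $O$ is a
Haar orthogonal matrix and $D$ is a deterministic diagonal matrix with
$\|D\|\le K$. After conditioning on the spectrum, this covers the random
orthogonal model \cite{MPR} and the Gaussian Hopfield model.

\paragraph{The fully frustrated hypercube.} Here $n=2^N$, and $A$ is
$\beta/\sqrt N$ times a signed adjacency matrix of the $N$-cube in which
every square has sign $-1$. Thus $A^2=\beta^2I$. This model has no disorder,
but is believed to be glassy \cite{MPR2}.

\subsection{Delocalized matrices}

\begin{defn}[Delocalization]
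For a matrix $M$, let $[M]^2=\frac1n\sum_i\max_{j\ne i}M_{ji}^2$. Define
\[
\Delta_k(A)=\sup\,[AD_1AD_2\cdots D_{k-1}A],\qquad
\Delta(A)=\sup_{k\ge1}\frac{\Delta_k(A)}{(1+\|A\|)^k},
\]
where the first supremum is over real diagonal matrices with $\|D_l\|\le1$.
A sequence of matrices of bounded norm is \emph{delocalized} if
$\Delta(A)\to0$.
\end{defn}

The seminorm $[\cdot]$ vanishes on diagonal matrices and does not increase
under multiplication by diagonal contractions. Also
$[M]\le\|M\|_F/\sqrt n\le\|M\|$. So a bounded sequence is delocalized if and
only if $\Delta_k(A)\to0$ for every $k$. This property survives
multiplication by bounded scalars, addition of bounded diagonal matrices, and
addition of bounded symmetric $A'$ with $\Tr A'^2=o(n)$. In particular,
bounded mean-field matrices are delocalized.

\begin{lem}\label{lem:ex}
In each example of Section \ref{sec:ex}, $\Delta(A)\to0$ in probability.
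\end{lem}

The proof is in the appendix.

\subsection{TAP states}

Let $\pi$ be a distribution on $\mathcal C_n$ and let $X\sim\pi$. We write
$m=\E X$, $\Sigma=\Cov X$ and $\chi_i=1-m_i^2$. The vector of local fields is
$H=h+AX$.

\begin{defn}[Defect]
The \emph{defect} of $\pi$ with respect to $(A,h)$ is
\[
d(\pi)=\frac1n\sum_id_i,\qquad d_i=\E\big|\E[X_i\mid X_{-i}]-\tanh H_i\big|.
\]
The Ising model itself has defect zero.
\end{defn}

\begin{defn}[TAP state]\label{def:tap}
We call $\pi$ an \emph{$(\eps,\eta)$-TAP state} for $(A,h)$ if
$d(\pi)\le\eps$ and there is a real diagonal matrix $\Lambda$, with
$\|\Lambda\|\le\eta^{-3}$, such that:
\begin{enumerate}
\item $\|\Sigma-(\Lambda-A+\ii\eta)^{-1}\|_*\le\eps n$.
\item All but $\eps n$ sites have $\chi_i>0$ and satisfy the following. With
$V_i=\Lambda_{ii}-1/\chi_i$ and $a_i=h_i+(Am)_i-V_im_i$,
\[
|m_i-\tanh a_i|\le\eps,\qquad
W_1\big(H_i,\ a_i+V_iX_i+|V_i|^{1/2}\Gamma_1\big)\le\eps .
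\]
\end{enumerate}
\end{defn}

The term $\ii\eta$ makes item 1 insensitive to a few outlying eigenvalues.
Item 1 gives $\|\Sigma\|_F\le\eps n+\sqrt n/\eta$, so the overlap of two
independent samples from a TAP state is concentrated when $n$ is large. The
law in item 2 is that of a cavity field $N(a_i,V_i)$ plus the reaction
$V_iX_i$. For the SK model at high temperature it was found by Chatterjee
\cite{Ch}.

\section{Results}

\begin{thm}[Main Structural Theorem]\label{thm:main}
For every $K\ge1$ and $\eps\in(0,1)$ there exists $\delta>0$ with the
following property. Let $\|A\|\le K$, $|h|\le K\sqrt n$ and
$\Delta(A)\le\delta$. Let $\nu$ be the Ising model $(A,h)$, or any
distribution with $d(\nu)\le\delta$. Then there are $\eta\in[\delta,\eps]$
and a probability measure $\rho$ on distributions on $\mathcal C_n$ such that
\[
\nu=\int\pi\,d\rho(\pi),\qquad
\rho\big(\pi\text{ is an $(\eps,\eta)$-TAP state for }(A,h)\big)\ge1-\eps .
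\]
\end{thm}

\begin{rem}
The solutions of \eqref{eq:tap} and \eqref{eq:ow} with $\Sigma\succ0$ and
$\Sigma_{ii}=\chi_i$ are the critical points of
\[
f(m)+\mathrm{Ent}(m)+\frac12\max_{\Sigma\succ0,\ \Sigma_{ii}=\chi_i}
\Big(\Tr A\Sigma+\log\frac{\det\Sigma}{\prod_i\chi_i}\Big),
\]
where $\mathrm{Ent}(m)$ is the entropy of the product measure with mean $m$.
The matrix $\Lambda$ is the Lagrange multiplier of the inner problem. The
first two terms form the mean-field functional of \cite{EG}.
\end{rem}

For Gaussian couplings, $\Lambda$ can be eliminated.

\begin{cor}[Gaussian couplings]\label{cor:gauss}
Let $A$ have Gaussian couplings as in Section \ref{sec:ex}. Fix $\eps>0$ and
a sequence $\eps_n\to0$. With probability tending to one, the following holds
simultaneously for all $|h|\le K\sqrt n$ and all symmetric zero-diagonal $A'$
with $\|A'\|\le K$ and $\Tr A'^2\le\eps_nn$. The Ising model $(A+A',h)$ is a
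mixture which puts weight at least $1-\eps$ on states with
$\|\Sigma\|_F\le\eps n$ and
\[
\sum_i\Big|m_i-\tanh\Big(h_i+((A+A')m)_i-m_i\sum_js_{ij}(1-m_j^2)\Big)\Big|
\le\eps n .
\]
For the SK profile these states also satisfy Plefka's condition \cite{Pl},
$\frac{\beta^2}n\sum_i(1-m_i^2)^2\le1+\eps$.
\end{cor}

Taking $A=0$ gives the mean-field equation of \cite{EG}. The next two
corollaries use the freedom to have a small defect.

\begin{cor}[Glauber dynamics]\label{cor:glauber}
Let $K,\eps,\delta,A,h$ be as in Theorem \ref{thm:main}. Run the heat-bath
dynamics of $(A,h)$ from any initial distribution, updating one uniformly
random site per step. For all but $C(K)n/\delta^2$ values of $k$, the law
after $k$ steps satisfies the conclusion of Theorem \ref{thm:main}.
\end{cor}

\begin{cor}[Compositions]\label{cor:ld}
For every $K\ge1$ and $\eps\in(0,1)$ there is $\delta>0$ with the following
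property. Let $n\ge1/\delta$, $\|A\|\le K$, $|h|\le K\sqrt n$ and
$\Delta(A)\le\delta$. Let $\psi:\R\to\R$ have a $K$-Lipschitz derivative with
$|\psi'|\le K$. Then the distribution proportional to $e^{n\psi(f/n)}$ is a
mixture which puts weight at least $1-\eps$ on $(\eps,\eta)$-TAP states for
$(\beta A,\beta h)$. Here $\beta\in\psi'(\R)$ and $\eta\in[\delta,\eps]$ may
depend on the state.
\end{cor}

In \cite{EG}, distributions of this form serve as smoothed versions of the
uniform measure conditioned on $f\ge tn$, for $f$ of low complexity.
Corollary \ref{cor:ld} describes them for quadratic forms whose gradient
complexity may be of order $n$.

\begin{rem}
The proof of Theorem \ref{thm:main} uses compactness and gives no explicit
$\delta$. Its states are metastable states of a diffusion, and in glassy
models one expects exponentially many of these. We do not claim that the
mixture has entropy $o(n)$, and we do not compute the partition function.
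\end{rem}

For orthogonally invariant matrices we do obtain a decomposition which
carries $o(n)$ information. The \emph{tilt} $\tau_\theta\nu$ is the
distribution proportional to $e^{\ip\theta x}\nu(x)$. For a compactly
supported probability measure $\mu$ whose support has maximum $\lambda_+$,
set
\[
G_\mu(z)=\int\frac{d\mu(a)}{z-a},\qquad
R_\mu(\chi)=\inf\{z>\lambda_+:G_\mu(z)\le\chi\}-\frac1\chi .
\]
The function $R_\mu$ is continuous on $(0,\infty)$. It is the usual
$R$-transform for $\chi\le G_\mu(\lambda_+)\in(0,\infty]$.

\begin{thm}[Orthogonally invariant models]\label{thm:inv}
Let $A=ODO^T$ be as in Section \ref{sec:ex}, and suppose that the spectral
distribution of $D$ converges to $\mu$. Let $h$ be deterministic with
$|h|\le K\sqrt n$, let $\nu$ be the Ising model $(A,h)$ and let $X\sim\nu$.
There is a sequence $t=t_n\to0$ such that $\theta=tX+\sqrt t\,\Gamma$
satisfies
\[
\nu=\E[\tau_\theta\nu\mid A],\qquad I(X;\theta\mid A)\le tn/2,
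\]
and the following holds. Let $m$ and $\Sigma$ be the mean and covariance of
$\tau_\theta\nu$, and let $\chi=1-|m|^2/n$. Then, in probability,
\[
\frac1n\big\|m-\tanh\big(h+Am-R_\mu(\chi)m\big)\big\|_1\to0,\qquad
\big(\chi-G_\mu(\lambda_+)\big)_+\to0,\qquad\frac{\|\Sigma\|_F}n\to0 .
\]
\end{thm}

Section \ref{sec:main} proves Theorem \ref{thm:main}, Section \ref{sec:inv}
proves Theorem \ref{thm:inv}, and Section \ref{sec:app} proves the
corollaries.

\section{Proof of main theorem}\label{sec:main}

\subsection{Notation and review}

We work with sequences of systems satisfying $\|A\|\le K$ and
$|h|\le K\sqrt n$, and suppress the index. By $o(n)$ we mean $n$ times a
quantity which tends to zero along the sequence. Constants $C$ depend only on
$K$, and constants $C_t$ also on $t$.

Set $c=K+1$ and $B=A+cI$, so that $I\preceq B\preceq2cI$ and $B_{ii}=c$. The
\emph{lift} of $X\sim\pi$ is
\[
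Y=h+BX+B^{1/2}\Gamma .
\]
This is the Hubbard--Stratonovich field, as used in \cite{BB}. Let $\sigma$
be the law of $Y$ and let $\hat x(y)=\E[X\mid Y=y]$. Then
$\nabla\log\sigma(y)=\hat x(y)-B^{-1}(y-h)$ and $\E|Y|^2\le Cn$.

\begin{lem}\label{lem:lift}
\begin{enumerate}
\item The lift satisfies $\E|\E[X_i\mid X_{-i},Y]-\tanh Y_i|\le2d_i$. In
particular, $\E|\hat x(Y)-\tanh Y|^2\le4d(\pi)n$.
\item For every random vector $\tilde Y$ on the same probability space,
\[
d_i\le C\,\E\big|\E[X_i\mid X_{-i},\tilde Y]-\tanh\tilde Y_i\big|
+C\,\E|Y_i-\tilde Y_i| .
\]
\end{enumerate}
\end{lem}

We use two diffusions, driven by the same Brownian motion $W$:
\[
dY_t=(h-Y_t+B\hat x(Y_t))\,dt+\sqrt{2B}\,dW_t,\qquad
dZ_t=(h-Z_t+B\tanh Z_t)\,dt+\sqrt{2B}\,dW_t .
\]
Let $L$ and $L_0$ be their generators. The first diffusion is reversible with
respect to $\sigma$. Its semigroup is $P_t=e^{tL}$ and its Dirichlet form is
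$\mathcal E(u,v)=\int\ip{\nabla u}{B\nabla v}d\sigma$. Smooth functions with
bounded first and second derivatives lie in the domain of $L$.

The drift of the second diffusion has dimension-free bounds on its
derivatives. By Gr\"onwall's inequality, the derivative of $Z_t$ with respect
to $Z_0$ and to Cameron--Martin shifts of $W$ has norm at most $Ce^{Ct}$. The
first two derivatives of
\[
\Phi_t(y)=\E[Z_t\mid Z_0=y]
\]
obey the same bound, and $\partial_t\Phi_t=L_0\Phi_t$. If $Y_0=Z_0\sim\sigma$
and $u:\R^n\to\R^n$ is smooth, Lemma \ref{lem:lift} and Gr\"onwall's
inequality give
\begin{equation}\label{eq:couple}
\E|Y_t-Z_t|^2\le Ce^{Ct}d(\pi)n,\qquad
\int|(L-L_0)u|^2d\sigma\le C\,\mathrm{Lip}(u)^2d(\pi)n .
\end{equation}

We use two standard Gaussian inequalities \cite{BGL}. The Poincar\'e
inequality bounds the variance of a functional of $W$ by the mean squared
norm of its Cameron--Martin derivative. The logarithmic Sobolev and Talagrand
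inequalities show that a probability measure with density $p$ relative to
$N(a,B)$ is within $W_2$-distance $\|B\|(\E_p|\nabla\log p|^2)^{1/2}$ of
$N(a,B)$.

\begin{lem}\label{lem:fisher}
Let $p_T$ be the symmetric kernel of $P_T$ with respect to $\sigma$, and let
$Y_0\sim\sigma$. For every $T_0\ge1$ there is $T\in[T_0,2T_0]$ with
$\E|\nabla_2\log p_T(Y_0,Y_T)|^2\le Cn/T_0$, where $\nabla_2$ is the gradient
in the second variable.
\end{lem}

Lemmas \ref{lem:lift} and \ref{lem:fisher} are proved in the appendix.

Call a sequence $(A,h,\pi)$ \emph{admissible} if $d(\pi)\to0$ and there are
measures $\tilde\sigma$ on $\R^n$, satisfying Poincar\'e inequalities with
constants $\varpi\ge1$, such that
\[
W_2(\sigma,\tilde\sigma)^2=o(n),\qquad\varpi\,\Delta(A)^2\to0 .
\]
The heart of the proof is that an admissible distribution is a TAP state as
soon as the diffusion forgets its starting point.

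\begin{prop}\label{prop:main}
For every $K$ and $\eps$ there is $\alpha>0$, and then for every $t>0$ there
is $\eta\in(0,\eps]$, with the following property. If $(A,h,\pi)$ is
admissible and $\Var\Phi_t(Y)\le\alpha^2n$, then $\pi$ is eventually an
$(\eps,\eta)$-TAP state.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose the theorem fails for some $K$ and $\eps$. Take counterexamples
$(A,h,\nu)$ for $\delta=1/j$, $j\to\infty$, and let $\alpha$ be given by
Proposition \ref{prop:main}. Let $(X,Y)$, $\sigma$ and $P_t$ refer to $\nu$,
and write $y$ for the identity map of $\R^n$.

The functions $\varphi_j(t)=\frac1n\int|P_ty|^2d\sigma$ are nonincreasing and
uniformly bounded. Pass to a subsequence on which they converge at all
integers, to a limit $\varphi$. Fix an integer $t\ge1$ with
$\varphi(t)-\varphi(\infty)\le\eps\alpha^2/4$, and let $\eta$ be given by
Proposition \ref{prop:main}. Choose integers $T_0\to\infty$ so slowly that
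\[
\varphi_j(t+2T_0)\to\varphi(\infty),\qquad
e^{T_0^2}\big(d(\nu)+\Delta(A)\big)\to0,
\]
and take $T$ from Lemma \ref{lem:fisher}. Run the reversible diffusion from
$Y$ for time $T$, with fresh noise, and call its endpoint $S$. Our
decomposition is
\[
\nu=\E\,\nu_S,\qquad\nu_S=\text{the law of $X$ given $S$}.
\]

Given $(S,X)$, the vector $Y$ has density proportional to $p_T(S,\cdot)$
relative to $N(h+BX,B)$. By Lemma \ref{lem:fisher} we can construct $Y'$,
with law $N(h+BX,B)$ given $(S,X)$, such that $\E|Y-Y'|^2\le Cn/T_0=o(n)$.
Given $S$, the vector $Y'$ is the lift of $\nu_S$. We check the three
hypotheses of Proposition \ref{prop:main} on average over $S$.

First, $X$ and $S$ are independent given $Y$, so
$\E[X_i\mid X_{-i},Y,S]=\E[X_i\mid X_{-i},Y]$. Part 2 of Lemma
\ref{lem:lift} for $\nu_S$, with $\tilde Y=Y$, followed by part 1 for $\nu$,
gives $\E\,d(\nu_S)\to0$.

Second, let $\tilde\sigma_S$ be the law of $Z_T$ started at $S$. Its
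Poincar\'e constant is at most $\varpi=Ce^{CT}$, and
$\varpi\Delta(A)^2\to0$. By reversibility, the law of $Y$ given $S$ is that
of $Y_T$ started at $S$. So \eqref{eq:couple} gives
$\E\,W_2(\mathrm{Law}(Y'\mid S),\tilde\sigma_S)^2=o(n)$.

Third, $\Phi_t$ is $C_t$-Lipschitz, and $\int|\Phi_t-P_ty|^2d\sigma=o(n)$ by
\eqref{eq:couple}. Hence, for large $j$,
\[
\E\Var(\Phi_t(Y')\mid S)=n\big(\varphi_j(t)-\varphi_j(t+T)\big)+o(n)
\le\eps\alpha^2n/2 .
\]

By Markov's inequality there are sets of values of $S$, of probability at
least $1-\eps/2-o(1)$, such that every sequence $s$ chosen from them makes
$(A,h,\nu_s)$ satisfy the hypotheses of Proposition \ref{prop:main}. Since
the choice is arbitrary, for large $j$ all of these $\nu_s$ are
$(\eps,\eta)$-TAP states. Once $1/j\le\eta$, this is a contradiction.
\end{proof}

It remains to prove Proposition \ref{prop:main}. From now on $(A,h,\pi)$ is
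an admissible sequence.

\subsection{Linear response}

We show that a perturbation of site $i$ moves the system in a direction which
does not depend on the form of the perturbation. We prove this at high
frequencies, where only short times matter, and reach low frequencies by
analytic continuation. Relating TAP equations to dynamical response is an
idea from physics \cite{SZ,Bi}, and response functions are used under a rapid
mixing assumption in \cite{FMWW}.

For $\operatorname{Re}\lambda>0$, split the covariance on $L^2(\sigma)$ into
a fast and a slow part:
\[
\fast(u,v)=\int u\cdot(-L)(\lambda-L)^{-1}v\,d\sigma,\qquad
\slow=\Cov-\fast .
\]
Both forms are symmetric, and both are positive semidefinite for real
$\lambda$. For maps $u,v:\R^n\to\R^n$, let $\fast[u,v]$ be the matrix with
entries $\fast(u_i,v_j)$, and similarly for the other forms. Since
$|\omega/(\lambda+\omega)|\le\min(1,\omega/|\lambda|)$ for $\omega\ge0$, the
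spectral theorem gives
\begin{equation}\label{eq:bounds}
\|\fast[u,v]\|\le\frac{C\,\mathrm{Lip}(u)\mathrm{Lip}(v)}{|\lambda|},\qquad
\|\fast[u,v]\|_*\le\sqrt{\Var u\,\Var v},\qquad
\fast[u,(\lambda-L)v]=\mathcal E[u,v].
\end{equation}
For $F\in C^1(\R)$ with bounded derivative, put
\[
Q^F=\fast[F(y),y],\qquad Q=\fast[y,y].
\]
Since $Ly=-\E[B^{1/2}\Gamma\mid Y]$, we have $\int(Ly_i)^2d\sigma\le c$. For
real $\lambda$, the Cauchy--Schwarz inequality for the spectral measure of
$y_i$ gives $c^2=\mathcal E(y_i,y_i)^2\le Q_{ii}(\lambda c+c)$. That is,
\begin{equation}\label{eq:lower}
(1+\lambda)Q_{ii}\ge c .
\end{equation}

\begin{prop}\label{prop:lr}
For every such $F$ and every $\lambda>0$,
\[
\big\|Q^F-\diag(Q^F_{ii}/Q_{ii})\,Q\big\|_*=o(n).
\]
\end{prop}

To prove this, start the second diffusion at $Z_0=Y$. Let
$D_t=\diag(\tanh'Z_t)$, and let $D^i_t$ be $D_t$ with its $i$-th entry
replaced by zero. For $s\le t$, let $U(t,s)$ and $U^i(t,s)$ solve
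\[
\partial_tU=BD_tU,\qquad\partial_tU^i=BD^i_tU^i,\qquad U(s,s)=U^i(s,s)=I .
\]
Both have norm at most $e^{\|B\|(t-s)}$, and the Jacobian of $Z_0\mapsto Z_t$
is $e^{-t}U(t,0)$. Define the \emph{cavity response}
$g^i(t,s)=U^i(t,s)Be_i$. The two forms of Duhamel's formula give
\begin{align}
U(t,s)Be_i-g^i(t,s)
&=\int_s^tU(t,r)Be_i\;(D_r)_{ii}\,g^i_i(r,s)\,dr\label{eq:duh1}\\
&=\int_s^tg^i(t,r)\;(D_r)_{ii}\,(U(r,s)B)_{ii}\,dr.\label{eq:duh2}
\end{align}
The next lemma is the only place where delocalization is used.

\begin{lem}\label{lem:self}
Let $M$ be a sequence of deterministic real matrices with $\|M\|\le1$. Put
$\Theta_i(t,s)=\ip{Me_i}{g^i(t,s)}$ and $\vartheta(t)=\E\,\Theta(t,0)$. Then
for all fixed $s\le t$,
\[
\E|\Theta(t,s)-\vartheta(t-s)|^2=o(n).
\]
\end{lem}

\begin{proof}
Consider a product of $k$ factors $B$ separated by diagonal contractions.
Expanding $B=A+cI$ shows that its seminorm $[\cdot]$ is at most
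$(2c)^k\Delta(A)$. Expanding $U$ in iterated integrals, we get
$[U(t,s)B]\le C_t\Delta(A)$ for every path.

Let $g(t,s)$ be the matrix with columns $g^i(t,s)$. By \eqref{eq:duh1}, it
equals $U(t,s)B$ minus an integral of the matrices $U(t,r)B$ multiplied by
bounded diagonal matrices. So for every path,
\[
\|g(t,s)\|\le C_t,\qquad[g(t,s)]\le C_t\Delta(A).
\]

Regard $\Theta(t,s)$ as a function of the path $Z$. Its derivative in a
direction $z$ is $\int_s^tJ(r)z_r\,dr$, where
\[
J(r)_{ij}=\mathbf 1_{j\ne i}\;b^i_j\;g^i_j(r,s)\,(\tanh''Z_r)_j,\qquad
b^i=BU^i(t,r)^TMe_i .
\]
Since $|b^i|\le C_t$, we have
$\|J(r)\|_F^2\le C_tn[g(r,s)]^2\le C_tn\Delta(A)^2$. By Cauchy--Schwarz we
also have $|J(r)v|^2\le C_t\sum_{i,j}g^i_j(r,s)^2v_j^2\le C_t|v|^2$.
Therefore $\Theta(t,s)$ is $C_t$-Lipschitz in $Z_0$, and its derivative in
$(Z_0,W)$ has squared Hilbert--Schmidt norm at most $C_tn\Delta(A)^2$.

If $Z_0$ had law $\tilde\sigma$, the Poincar\'e inequalities for
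$\tilde\sigma$ and $W$ would give
$\Var\Theta(t,s)\le C_t\varpi\Delta(A)^2n=o(n)$. By the Lipschitz bound,
$\Var\Theta(t,s)=o(n)$ also for $Z_0\sim\sigma$.

Finally, $\Theta(t,s)$ is distributed as $\Theta(t-s,0)$ for the diffusion
started from the law of $Z_s$. By \eqref{eq:couple}, this law is within
$o(\sqrt n)$ of $\sigma$ in $W_2$. The Lipschitz bound then gives
$|\E\,\Theta(t,s)-\vartheta(t-s)|^2=o(n)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lr}]
First let $\lambda$ be real and larger than a suitable constant $C$. Then
$u=\int_0^\infty e^{-\lambda t}\Phi_t\,dt$ has bounded first and second
derivatives, and $(\lambda-L_0)u=y$. So $y=(\lambda-L)u+(L-L_0)u$. By
\eqref{eq:couple} and \eqref{eq:bounds},
$\|Q^F-\mathcal E[F(y),u]\|_*=o(n)$. This is a representation of
Helffer--Sj\"ostrand type \cite{HS}.

Write $x_i\simeq x_i'$ if $\sum_i|x_i-x'_i|=o(n)$. For $M$ as in Lemma
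\ref{lem:self}, we have shown that
\[
(Q^FM)_{ii}\simeq\int_0^\infty e^{-(1+\lambda)t}\,
\E\big[F'(Y_i)\ip{Me_i}{U(t,0)Be_i}\big]\,dt .
\]
By \eqref{eq:duh2}, the inner product equals
$\Theta_i(t,0)+\int_0^t\Theta_i(t,r)k_i(r)\,dr$, where
$k_i(r)=(D_r)_{ii}(U(r,0)B)_{ii}$. All these terms are bounded by $Ce^{Ct}$.
By Lemma \ref{lem:self} and dominated convergence, we may replace
$\Theta_i(t,r)$ by $\vartheta_i(t-r)$. The Laplace transform of the resulting
convolution factors:
\[
(Q^FM)_{ii}\simeq
\Big(\int_0^\infty e^{-(1+\lambda)t}\vartheta_i(t)\,dt\Big)\cdot
\E\Big[F'(Y_i)\Big(1+\int_0^\infty e^{-(1+\lambda)r}k_i(r)\,dr\Big)\Big].
\]
Both factors are bounded. The first does not depend on $F$, and the second
does not depend on $M$. Apply this to $F$ and to the identity function, and
to $M$ and to $I$. We obtain $Q_{ii}(Q^FM)_{ii}\simeq Q^F_{ii}(QM)_{ii}$, and
hence
\begin{equation}\label{eq:vitali}
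\frac1n\Tr\Big[\big(\diag(Q_{ii})\,Q^F-\diag(Q^F_{ii})\,Q\big)M\Big]\to0 .
\end{equation}

The left side of \eqref{eq:vitali} is analytic in
$\operatorname{Re}\lambda>0$, and is $O(|\lambda|^{-2})$ uniformly along the
sequence by \eqref{eq:bounds}. By Vitali's theorem, \eqref{eq:vitali} holds
for every $\lambda>0$. Given such a $\lambda$, choose $M$ so that the trace
equals the nuclear norm of the matrix in parentheses, and divide the rows by
$Q_{ii}$ using \eqref{eq:lower}.
\end{proof}

\subsection{Approximate fixed point}

We identify the law at a single site by a Stein equation, in the spirit of
\cite{Ch}. For a random pair $(X,Y)\in\{-1,1\}\times\R$ with $m=\E X$, and a
real number $\kappa$, let
\[
\St(F)=\E\big[F'(Y)+F(Y)\big(\tanh Y-m-\kappa(Y-\E Y)\big)\big].
\]
Fix a dense sequence $F_1,F_2,\dots$ in $C^1_c(\R)$.

\begin{lem}\label{lem:site}
Consider a sequence of such triples in which $\E Y^2$ and $\kappa$ are
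bounded, $\E|\E[X\mid Y]-\tanh Y|\to0$, and $\St(F_l)\to0$ for every $l$.
Then every subsequential limit has $\kappa>0$ and, with $a=\E Y-m/\kappa$,
\[
m=\tanh a,\qquad\mathrm{Law}(Y\mid X)=N(a+X/\kappa,\,1/\kappa).
\]
\end{lem}

The proof is in the appendix.

\begin{proof}[Proof of Proposition \ref{prop:main}]
The number $\alpha\le1$ will be chosen in Step 4, depending only on $K$ and
$\eps$. All inequalities are meant to hold eventually along the sequence.

\emph{Step 1: the slow part is small.} Let $u=\int_0^t\Phi_s\,ds$. Then
$y=-Lu+\Phi_t+(L-L_0)u$. By the spectral theorem,
$\Tr\slow[Lu,Lu]\le\lambda\Tr\mathcal E[u,u]\le\lambda C_tn$. Fix
$\lambda\in(0,\alpha^2]$ with $\lambda C_t\le\alpha^2$. Since $\slow$ is
dominated by the covariance, the hypothesis on $\Phi_t$ and
\eqref{eq:couple} give
\begin{equation}\label{eq:slow}
\Tr\slow[y,y]\le5\alpha^2n .
\end{equation}

\emph{Step 2: the covariance.} We have $\Cov Y=B\Sigma B+B$. Define a real
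symmetric matrix $\Sigma'$ by
\[
(1+\lambda)Q=B\Sigma'B+B .
\]
By \eqref{eq:bounds} and \eqref{eq:slow},
\begin{equation}\label{eq:sig}
\|\Sigma'\|\le C/\lambda,\qquad\|\Sigma-\Sigma'\|_*\le C\alpha^2n .
\end{equation}
Now $(\lambda-L)y=(1+\lambda)y-h-B\hat x$ and $\mathcal E[y,y]=B$. So
\eqref{eq:bounds} gives $(1+\lambda)Q-B\,\fast[\hat x,y]=B$, which says that
$\fast[\hat x,y]=\Sigma'B$. By Lemma \ref{lem:lift} and \eqref{eq:bounds},
$\|\Sigma'B-Q^{\tanh}\|_*=o(n)$. Put
\[
p_i=(1+\lambda)Q_{ii},\qquad q_i=(\Sigma'B)_{ii},\qquad
\gamma_i=\frac{q_i}{p_i},\qquad
\kappa_i=\frac{1+q_i}{p_i}=\frac{(QB^{-1})_{ii}}{Q_{ii}} .
\]
Apply Proposition \ref{prop:lr} to $F=\tanh$ and multiply on the right by
$B^{-1}$. This gives
\begin{equation}\label{eq:dyson}
\|\Sigma'-\diag(\gamma_i)(B\Sigma'+I)\|_*=o(n).
\end{equation}
Since $\gamma_i(1+q_i)=\kappa_iq_i$, the diagonal of \eqref{eq:dyson},
together with \eqref{eq:sig}, gives
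\begin{equation}\label{eq:chi}
\sum_i|\chi_i-\kappa_iq_i|\le C\alpha^2n .
\end{equation}

Let $\eta\le\min(\eps,\alpha^2\lambda^2,1/(2c))$. Let $\tilde\gamma$ be the
diagonal matrix with entries $\gamma_i$ if $|\gamma_i|\ge\eta^2$, and
$\eta^2$ otherwise. Define
\[
\Lambda=\tilde\gamma^{-1}-cI,\qquad G=(\Lambda-A+\ii\eta)^{-1}
=(\tilde\gamma^{-1}-B+\ii\eta)^{-1}.
\]
Then $\|\Lambda\|\le\eta^{-3}$. By \eqref{eq:dyson}, the matrix
$E=\Sigma'-\tilde\gamma(B\Sigma'+I)$ has $\|E\|_*\le C\eta^2n/\lambda$.
Multiplying it by $G\tilde\gamma^{-1}=I+G(B-\ii\eta)$, whose norm is at most
$C/\eta$, we find
\[
\Sigma'-G(I+\ii\eta\Sigma')=G\tilde\gamma^{-1}E .
\]
As $\Sigma'$ is real symmetric, $\|(I+\ii\eta\Sigma')^{-1}\|\le1$. Hence
\[
\|G-\Sigma'\|_*\le\eta\|\Sigma'\|^2n+C\eta n/\lambda\le C\alpha^2n .
\]
With \eqref{eq:sig}, this proves item 1 of Definition \ref{def:tap} for
small $\alpha$.

\emph{Step 3: the Stein equation.} Let $\St_i$ refer to $(X_i,Y_i,\kappa_i)$,
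and let $\xi=B^{-1}(Y-h)$. Then $\E\xi_i=m_i$ and $\Var\xi_i\le2$. Since
$\kappa_i=\fast(y_i,\xi_i)/Q_{ii}$, Cauchy--Schwarz and \eqref{eq:lower} give
$|\kappa_i|\le2$. Integration by parts against $\sigma$ gives
\begin{equation}\label{eq:ibp}
\St_i(F)=\Cov\big(F(Y_i),\,\xi_i-\kappa_iY_i\big)
+\E\big[F(Y_i)(\tanh Y_i-\hat x_i(Y))\big].
\end{equation}
Take $F\in C_c^1(\R)$ and sum absolute values over $i$. The last term
contributes $o(n)$, by Lemma \ref{lem:lift}. The fast part of the covariance
is the $i$-th diagonal entry of $(Q^F-\diag(Q^F_{ii}/Q_{ii})Q)B^{-1}$, so it
contributes $o(n)$ by Proposition \ref{prop:lr}. The slow part contributes at
most $3\|\slow[F(y),y]\|_*$, which we bound by Cauchy--Schwarz and
\eqref{eq:slow}. Thus
\begin{equation}\label{eq:stein}
\sum_i|\St_i(F)|\le C\|F\|_\infty\,\alpha n .
\end{equation}

\emph{Step 4: most sites are good.} Choose $R=R(K,\eps)$ so that
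$\E Y_i^2\le R$ for all but $\eps n/2$ sites. We claim that there is
$r=r(K,\eps)>0$ with the following property. Suppose that $\E Y_i^2\le R$,
and that each of
\[
d_i,\qquad|\chi_i-\kappa_iq_i|,\qquad|\St_i(F_l)|\quad(l\le1/r)
\]
is at most $r$. Then $\gamma_i\ge r$, and site $i$ satisfies item 2 of
Definition \ref{def:tap} with $\Lambda_{ii}=1/\gamma_i-c$.

If not, take offending sites, from any systems and with any $\lambda\le1$,
for $r\to0$. We have $c\le p_i\le2R$ and
$|q_i|=|\fast(\hat x_i,y_i)|\le\sqrt R$, so we may pass to a limit. Lemma
\ref{lem:site} applies, by Lemma \ref{lem:lift}. In the limit $\kappa>0$,
$m=\tanh a$ and $\kappa q=\chi>0$. Hence $\gamma=q/p>0$ and
\[
V+c=\frac1\gamma-\frac1\chi=\frac{1+q}{\kappa q}-\frac1{\kappa q}
=\frac1\kappa .
\]
Since $\E Y_i=h_i+(Am)_i+cm_i$, the numbers $a_i$ of Definition
\ref{def:tap} converge to $a$. Moreover, $Y_i$ is $H_i+cX_i$ plus an
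independent $N(0,c)$ variable. Dividing characteristic functions, the
limiting law of $H_i$ given $X_i$ is $N(a+VX_i,V)$; in particular $V\ge0$.
Second moments are bounded, so the convergence holds in $W_1$. The sites are
therefore eventually not offending, which proves the claim.

Now choose $\alpha$ small enough for Step 2, and so that, by \eqref{eq:chi},
\eqref{eq:stein} and Markov's inequality, at most $\eps n/2$ sites violate
one of the bounds by $r$. Finally require $\eta^2\le r$, so that
$\tilde\gamma_{ii}=\gamma_i$ at the remaining sites. This proves item 2.
\end{proof}

\section{Proof of the theorem on invariant models}\label{sec:inv}

The decomposition is given by Eldan's stochastic localization \cite{E2}. In
place of Proposition \ref{prop:lr} we integrate by parts on the orthogonal
group, a technique familiar from random matrix theory \cite{PV}.

\begin{proof}[Proof of Theorem \ref{thm:inv}]
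The law of $X$ given $(O,\theta)$ is $\tau_\theta\nu$. This gives the mixture
identity, and the information bound is the usual one for a Gaussian channel.
We use the standard identity $\frac d{dt}\E\Tr\Sigma=-\E\Tr\Sigma^2$
\cite{E2}. Fix $t_0\in(0,1)$. Since $0\le\Tr\Sigma\le n$, we can choose
$t\in[t_0,2t_0]$ with
\begin{equation}\label{eq:pure}
\E\Tr\Sigma^2\le n/t_0 .
\end{equation}
It suffices to prove the three limits for fixed $t_0$, with $h+\theta$ in
place of $h$. Indeed $\E\|\theta\|_1\le(t+\sqrt t)n$, so we may then let
$t_0\to0$ slowly. The third limit follows from \eqref{eq:pure}.

Write $\E_\theta$ for expectation given $(O,\theta)$. All covariances below
are conditional on $(O,\theta)$. Let $B=A+cI$, $U=BX+B^{1/2}\Gamma$ with
fresh noise, $Y=h+\theta+U$ and $\xi=B^{-1}U$. Then
$\E_\theta[X\mid Y]=\tanh Y$, and the conditional density of $U$ is
\[
\mathcal Z(h+\theta)^{-1}e^{-\ip u{B^{-1}u}/2}\prod_i\cosh(h_i+\theta_i+u_i).
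\]
Here $\mathcal Z$ is the Ising partition function, up to a factor depending
only on $D$. Let $U^1,\dots,U^k$ be conditionally independent copies of $U$,
with $k$ a large enough constant, and put $v=U^1-U^2$. For a continuous
function $\varphi$ of $b\in[1,2c]$, set
\[
\mu_B(\varphi)=\tfrac1n\Tr\varphi(B),\qquad
\varrho(\varphi)=\tfrac1n\Tr(\varphi(B)\Cov U),\qquad
c_1=\varrho(1/b),\qquad c_2=\varrho(1).
\]
Then $1\le c_2\le C$, and $\kappa=c_1/c_2$ lies in $[1/(2c),1]$. Since
$|U|^2/n$ has bounded moments, the error terms below hold in every $L^p$.

\emph{Step 1: overlaps.} Let $M$ be a bounded symmetric matrix depending only
on $O$. Then $\ip\theta{M\theta}=t^2\ip X{MX}+t\Tr M+O(\sqrt n)$. So
quadratic forms in $X$, and therefore in $U$, are determined by $(O,\theta)$
up to $o(n)$. Also $\|\Cov U\|=o(n)$, by \eqref{eq:pure}. It follows that
\begin{equation}\label{eq:overlap}
\ip{U^1}{\varphi(B)v}=n\varrho(\varphi)+o(n),\quad
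\ip{U^2}{\varphi(B)v}=-n\varrho(\varphi)+o(n),\quad
\ip z{\varphi(B)v}=o(n),
\end{equation}
for any $z$ of length $O(\sqrt n)$ which is conditionally independent of
$(U^1,U^2)$.

\emph{Step 2: integration by parts.} Let $\partial_{ij}$ be the derivative
along $O\mapsto e^{s\Omega}O$, where $\Omega=e_ie_j^T-e_je_i^T$, with
$\theta$ and the $U^l$ held fixed. Given $O$, the density of
$(\theta,U^1,\dots,U^k)$ is
\[
\mathcal Z(h)^{-1}\mathcal Z(h+\theta)^{1-k}\prod_le^{-\ip{U^l}{B^{-1}U^l}/2}
\]
times a factor which does not depend on $O$. Its logarithmic derivative is
\[
\sum_l\big(\xi^l_iU^l_j-U^l_i\xi^l_j\big)
-(k-1)\,\E_\theta[\xi_iU_j-U_i\xi_j]-\E[\xi_iU_j-U_i\xi_j\mid O].
\]
Let $g=\varphi(B)v$. Since
$\partial_{ij}\varphi(B)=\Omega\varphi(B)-\varphi(B)\Omega$, we have
$\sum_j\partial_{ij}g_j=n(\mu_B(\varphi)v_i-g_i)$.

Let $w$ be a vector of length $O(\sqrt n)$ which is a function of
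$(O,\theta,U^1,\dots,U^k)$, smooth in $O$. By invariance of Haar measure,
$\E\,\partial_{ij}\E[w_ig_j\mid O]=0$. Sum over $i,j$ and divide by $n^2$. By
\eqref{eq:overlap}, only the terms $l=1,2$ of the logarithmic derivative
survive. We get
\begin{equation}\label{eq:ward}
\frac1n\E\Big\langle w,\big(\varrho(\varphi)B^{-1}-\varrho(\varphi/b)
-\varphi(B)+\mu_B(\varphi)\big)v\Big\rangle
+\frac1{n^2}\E\sum_{i,j}g_j\partial_{ij}w_i=o(1).
\end{equation}

\emph{Step 3: the fixed point equation.} Let $F$ and $F'$ be bounded and
continuous. Let $\St_i$ refer to $(X_i,Y_i,\kappa)$ under $\E_\theta$.
Integration by parts in $U$ gives
\[
c_2\St_i(F)=\Cov(F(Y_i),\,c_2\xi_i-c_1U_i),\qquad
c_1=1+\frac1n\sum_j\Cov(U_j,\tanh Y_j).
\]
By the second formula and the definition of $\St_i$, the quantity
$c_2\St_i(F)$ is a polynomial in $\E_\theta$-averages of functions of
$(\theta,U)$ alone. Using a different copy $U^l$, $l\ge3$, for each factor,
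we write it as $\E_\theta r_i$. Here $r_i$ does not involve $O$, and
\[
|r_i|\le C_F\Big(1+\sum_l|U^l_i|\Big)\Big(1+\sum_l|U^l|^2/n\Big).
\]
Take $\varphi=1$ and $w_i=F(Y^1_i)r_i$ in \eqref{eq:ward}. This gives
$\frac1n\sum_i\E(c_2\St_i(F))^2\to0$. By Markov's inequality and Lemma
\ref{lem:site}, used as in Step 4 of the previous proof,
\begin{equation}\label{eq:fp}
\tfrac1n\|m-\tanh(h+\theta+Bm-m/\kappa)\|_1\to0\quad\text{in probability}.
\end{equation}

Next take $F=\tanh$, for which $F'+F\tanh=1$. Averaging $\St_i(F)$ over $i$
gives $\chi=\kappa(c_1-1)+o(1)$. Also
$\chi\ge\frac1n\sum_i\E_\theta\tanh'Y_i$, which is bounded away from zero in
probability. So $\zeta=c_2/(c_1-1)$ is tight, and in probability
\begin{equation}\label{eq:zeta}
\zeta-1/\chi-1/\kappa\to0 .
\end{equation}

\emph{Step 4: the $R$-transform.} Fix $\varphi$ and let
$e=(c_1-1)\varrho(\varphi)-c_2\varrho(\varphi/b)+c_2\mu_B(\varphi)$. Write
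$e=\E_\theta r$, where $r$ is a polynomial in quadratic forms
$\frac1n\ip{U^l}{\phi(B)U^{l'}}$ with $l,l'\ge3$. Take $w=rv$ in
\eqref{eq:ward}. The first term is $2\E e^2$. The sum in the second term is
the derivative of $r$ along $vg^T-gv^T$. This matrix has norm $O(n)$, so the
sum is $O(n)$. Hence $\E e^2\to0$.

Let $\varrho_\Sigma(\varphi)=\frac1n\Tr(\varphi(B)\Sigma)$. This is a
positive measure of mass $\chi$, and $\varrho=b^2\varrho_\Sigma+b\mu_B$. Take
any subsequential limit in law of
$(\varrho_\Sigma,\zeta,\kappa,\Tr\Sigma^2/n)$. In the limit, $\mu_B$ is
$\mu$ shifted by $c$, and the identities $e=0$ become
\[
(\zeta-b)\,\varrho_\Sigma=\mu_B .
\]
Since $\varrho_\Sigma(\varphi)^2\le\mu_B(\varphi^2)\Tr\Sigma^2/n$, the bound
\eqref{eq:pure} makes $\varrho_\Sigma$ absolutely continuous with respect to
$\mu_B$. Its density must be $1/(\zeta-b)$, and must be positive. Thus
$\zeta-c\ge\lambda_+$ and $\chi=G_\mu(\zeta-c)\le G_\mu(\lambda_+)$. By
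\eqref{eq:zeta}, $1/\kappa-c=R_\mu(\chi)$ in every such limit. Substituting
into \eqref{eq:fp} completes the proof.
\end{proof}

\section{Example applications}\label{sec:app}

\subsection{Gaussian couplings}

\begin{proof}[Proof of Corollary \ref{cor:gauss}]
Let $\eps'$ be much smaller than $\eps$, and let $\delta$ be given by Theorem
\ref{thm:main} for $2K$ and $\eps'$. By Lemma \ref{lem:ex}, with probability
tending to one the theorem applies to all the pairs $(A+A',h)$.

For deterministic $\eta\in[\delta,\eps']$ and diagonal $\Lambda$ with
$\|\Lambda\|\le\delta^{-3}$, let $G=(\Lambda-A+\ii\eta)^{-1}$ and
$g_i=\E G_{ii}$. Put $s=\max s_{ij}$. The map $A\mapsto G$ is
$\delta^{-2}$-Lipschitz in Frobenius norm, so $\Var G_{ii}=O(s)$. Gaussian
integration by parts gives
$\E(AG)_{ii}=\sum_js_{ij}\E(G_{ii}G_{jj}+G_{ij}^2)$. Hence, uniformly in
$i$, $\Lambda$ and $\eta$,
\begin{equation}\label{eq:qve}
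g_i\Big(\Lambda_{ii}+\ii\eta-\sum_js_{ij}g_j\Big)=1+o(1).
\end{equation}
By Gaussian concentration, $\frac1n\sum_i|G_{ii}-g_i|$ exceeds any fixed
positive number with probability $e^{-\Omega(n/s)}$. A union bound over a net
of size $e^{O(n)}$ shows that it tends to zero in probability, uniformly in
$(\Lambda,\eta)$. Replacing $A$ by $A+A'$ changes $G$ by $o(n)$ in nuclear
norm. So every $(\eps',\eta)$-TAP state for $(A+A',h)$ satisfies
\[
\sum_i|\chi_i-g_i|\le2\eps'n,\qquad
\sum_i\Big|\sum_js_{ij}(\chi_j-g_j)\Big|\le2K\eps'n .
\]

We also have $\chi_i\ge\E\tanh'H_i-2d_i$ and $|H|^2\le Cn$. So, for small
$\eps'$, at all but $\eps n/10$ sites $\chi_i$ is bounded below by a positive
constant depending only on $K$ and $\eps$. Dividing \eqref{eq:qve} by $g_i$
then shows that $|V_i-\sum_js_{ij}\chi_j|\le\eps/10$ at all but $\eps n/5$
sites. The equation follows from item 2 of Definition \ref{def:tap}, and the
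bound on $\|\Sigma\|_F$ from item 1.

For the SK profile, multiply \eqref{eq:qve} by $\bar g_i$, take imaginary
parts and average over $i$. With
$u=-\frac1n\sum_i\operatorname{Im}g_i\ge0$, this gives
$(\eta+\beta^2u)\frac1n\sum_i|g_i|^2=u+o(1)$. Therefore
$\frac{\beta^2}n\sum_i|g_i|^2\le1+o(1)$. Plefka's condition follows from
$\chi_i^2\le|g_i|^2+2|\chi_i-g_i|$.
\end{proof}

\subsection{Glauber dynamics}

\begin{proof}[Proof of Corollary \ref{cor:glauber}]
We use entropy dissipation, as in \cite{LMRRW}. Let $\nu$ be the Ising model,
let $\pi_k$ be the law after $k$ steps, and let $\pi_k^i$ be the result of
updating site $i$ in $\pi_k$. By the chain rule and Pinsker's inequality,
\[
\mathrm{KL}(\pi_k\|\nu)-\mathrm{KL}(\pi_k^i\|\nu)
=\mathrm{KL}(\pi_k\|\pi_k^i)\ge d_i(\pi_k)^2/2 .
\]
By convexity, step $k+1$ lowers the relative entropy by at least
$d(\pi_k)^2/2$. Since $\mathrm{KL}(\pi_0\|\nu)\le n\log2+2\max|f|\le Cn$, we
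get $\sum_kd(\pi_k)^2\le Cn$. Theorem \ref{thm:main} applies whenever
$d(\pi_k)\le\delta$.
\end{proof}

\subsection{Large deviations}

\begin{proof}[Proof of Corollary \ref{cor:ld}]
Let $X$ have the given law, and condition on $S=f(X)/n+\Gamma_1/\sqrt n$. The
conditional Hamiltonian is $n\psi_S(f/n)$, where
$\psi_S(u)=\psi(u)-(u-S)^2/2$. With $\beta=\psi'(S)$ we have
$|\psi_S'(u)-\beta|\le(K+1)|u-S|$. By the mean value theorem,
$\E[X_i\mid X_{-i},S]=\tanh(\psi_S'(u_i)H_i)$ for some $u_i$ within
$2|H_i|/n$ of $f(X)/n$. So the expected defect of the conditional law, with
respect to $(\beta A,\beta h)$, is at most
\[
\frac Cn\sum_i\E\Big[|H_i|\Big(\frac{|\Gamma_1|}{\sqrt n}
+\frac{|H_i|}n\Big)\Big]\le\frac C{\sqrt n}.
\]
If $\delta$ is small enough, Theorem \ref{thm:main}, with $K^2$ and $\eps/2$,
therefore applies to the conditional law with probability at least
$1-\eps/2$.
\end{proof}

\appendix
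\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:ex}]
Fix $k$; constants may now depend on it. Consider a walk of length $k$
between two given distinct vertices of the $N$-cube. The directions in which
the endpoints differ are prescribed, and any other direction that is used is
used at least twice. So there are at most $CN^{(k-1)/2}$ such walks, and
$\Delta_k(A)\le C|\beta|^kN^{-1/2}$.

For the random examples, put $s=\max s_{ij}$ or $s=1/n$ respectively. In the
invariant case we may take $O\in SO(n)$. The logarithmic Sobolev inequalities
for Gaussian measures and for $SO(n)$ \cite{AGZ} give
$\Var u(A)\le Cs\,\E\|\nabla u\|_F^2$. They also give
$\Pr[u>\E u+x]\le e^{-x^2/(Cs)}$ when $u$ is $1$-Lipschitz in Frobenius norm.

Let $\tilde A$ be obtained from $A$ by truncating its eigenvalues to
$[-K,K]$. This map is $1$-Lipschitz in Frobenius norm, and $\tilde A=A$ with
probability tending to one. Fix $D_1,\dots,D_{k-1}$ and let
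$M=\tilde AD_1\cdots D_{k-1}\tilde A$, a $C$-Lipschitz function of $A$. The
law of $A$ is invariant under conjugation by diagonal sign matrices, so
$\E M_{ji}=0$ for $j\ne i$. For such entries, $\E M_{ji}^2\le Cs$ and
\[
\E M_{ji}^4=(\E M_{ji}^2)^2+\Var(M_{ji}^2)\le Cs\,\E M_{ji}^2 .
\]
Summing over $j\ne i$ gives $\E\max_{j\ne i}M_{ji}^4\le Cs$. So the seminorm
$[M]$ has mean at most $Cs^{1/4}$. It is a $C/\sqrt n$-Lipschitz function of
$A$, so it exceeds its mean by $x$ with probability at most
$e^{-x^2n/(Cs)}$. Since $s\to0$, we may take a union bound over an $x$-net of
the tuples $(D_l)$, of size at most $(3/x)^{kn}$. Hence $\Delta_k(A)\le Cx$
with probability tending to one, for every $x\in(0,1)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lift}]
Obtain $X^*$ from $X$ by resampling coordinate $i$ with mean $\tanh H_i$, and
let $Y^*$ be its lift. The pairs $(X,Y)$ and $(X^*,Y^*)$ are at total
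variation distance $d_i/2$. As a function of $x_i$, the joint density of
$(X^*,Y^*)$ is proportional to
\[
e^{x_iH_i}\,e^{\ip x{y-h}-\ip x{Bx}/2}\propto e^{x_iy_i}.
\]
So $\E[X^*_i\mid X^*_{-i},Y^*]=\tanh Y^*_i$. It follows that
$\E[(X_i-\tanh Y_i)\phi(X_{-i},Y)]\le2d_i$ whenever $|\phi|\le1$, which is
part 1.

For part 2, we have $\E[X_i-\tanh Y_i\mid X]=k(X_i,H_i)$, where
\[
k(x,H)=x-\E\tanh(H+cx+\sqrt c\,\Gamma_1).
\]
By the computation above, $k(\cdot,H)$ has mean zero when $x$ has mean
$\tanh H$. So $k(x,H)=\ell(H)(x-\tanh H)$, where
$\ell(H)=\frac12(k(1,H)-k(-1,H))\ge1-\tanh c$. Therefore
\[
(1-\tanh c)\,d_i\le\E\big|\E[X_i-\tanh Y_i\mid X_{-i}]\big| .
\]
Replace $Y_i$ by $\tilde Y_i$, at a cost of $\E|Y_i-\tilde Y_i|$, and apply
Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:fisher}]
Let $I(t)$ be the mutual information of $Y_0$ and $Y_t$. The entropy
dissipation identity \cite{BGL}, applied given $Y_0$, states that
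\[
I(1)-I(T)=\int_1^T\E\big|B^{1/2}\nabla_2\log p_t(Y_0,Y_t)\big|^2dt .
\]
Since $B\succeq I$, it is enough to show that $I(1)\le Cn$. The process
$Y_t-(1-t)Y_0$ runs from $0$ to $Y_1$. It has noise $\sqrt{2B}\,dW$ and drift
$h-Y_t+B\hat x(Y_t)+Y_0$, whose mean squared norm is at most $Cn$. By
Girsanov's theorem,
\[
I(1)\le\E\,\mathrm{KL}\big(\mathrm{Law}(Y_1\mid Y_0)\,\big\|\,N(0,2B)\big)
\le Cn.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:site}]
Second moments are bounded, so $\E Y$ passes to the limit. In the limit,
$\E[X\mid Y]=\tanh Y$ and $\St(F)=0$ for all $F\in C^1_c(\R)$. Thus the law
$p$ of $Y$ solves $p'=(\tanh y-m-\kappa(y-\E Y))p$ in the sense of
distributions, and
\[
p(y)\propto\cosh(y)\,e^{-my-\kappa(y-\E Y)^2/2}.
\]
This is integrable only if $\kappa>0$. The joint density of $(X,Y)$ is then
proportional to
\[
e^{xy-\kappa(y-a)^2/2}\propto e^{ax}\,e^{-\kappa(y-a-x/\kappa)^2/2},
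\]
which gives both conclusions.
\end{proof}

\end{document}
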